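\documentclass[a4paper,reqno]{amsart}
\usepackage[margin=3.2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[mathscr]{eucal}
\usepackage[shortlabels]{enumitem}
\usepackage{tikz-cd}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{introtheorem}{Theorem}
\renewcommand{\theintrotheorem}{\Alph{introtheorem}}
\newtheorem{introcorollary}[introtheorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{construction}[theorem]{Construction}
\numberwithin{equation}{section}

\DeclareMathOperator*{\colim}{colim}
\DeclareMathOperator{\Alg}{Alg}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\map}{map}
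\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\free}{free}
\DeclareMathOperator{\cof}{cof}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\Fun}{\mathrm{Fun}}
\newcommand{\Funlex}{\mathrm{Fun}^{\mathrm{lex}}}
\newcommand{\FunR}{\mathrm{Fun}^{\mathrm{R}}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Lie}{\mathrm{Lie}}
\newcommand{\SSeq}{\mathrm{SSeq}}
\newcommand{\Diff}{\mathscr{D}\mathrm{iff}}
\newcommand{\Mor}{\mathscr{M}\mathrm{or}_+}
\newcommand{\Cat}{\mathscr{C}\mathrm{at}}
\newcommand{\PrSym}{\mathscr{P}\mathrm{r}^{\mathrm{Sym}}}
\newcommand{\lev}{\otimes_{\mathrm{lev}}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\unit}{\mathbf{1}}
\newcommand{\bm}{\mathbf{m}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\sA}{\mathscr{A}}
\newcommand{\sB}{\mathscr{B}}
\newcommand{\sC}{\mathscr{C}}
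\newcommand{\sD}{\mathscr{D}}
\newcommand{\sE}{\mathscr{E}}
\newcommand{\sK}{\mathscr{K}}
\newcommand{\sM}{\mathscr{M}}
\newcommand{\sO}{\mathscr{O}}
\newcommand{\sP}{\mathscr{P}}
\newcommand{\sQ}{\mathscr{Q}}
\newcommand{\sR}{\mathscr{R}}
\newcommand{\sS}{\mathscr{S}}

\begin{document}

\title{Goodwillie derivatives and Lie algebra objects}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the $\infty$-category of algebras over the Goodwillie derivatives of the identity of a differentiable $\infty$-category $\sC$ is the tensor product of $\sC$ with the $\infty$-category of spectral Lie algebras. This extends the formula $\Sp(\sC)\simeq\sC\otimes\Sp$ from the first derivative to all derivatives. It characterizes the $\infty$-categories of operadic algebras, and it exhibits the Morita category of operads as the result of inverting the tensor product with Lie algebras. We also show that the tensor product of two $\infty$-categories of operadic algebras is again of this kind, and is governed by a derived form of Manin's black product.
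\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The Goodwillie derivatives of a functor are a sequence of multilinear functors that describe the layers of its Taylor tower \cite{Go}. Ching \cite{Ch1} found that the derivatives of the identity of pointed spaces form an operad, the spectral Lie operad $\LL$, and Arone--Ching \cite{AC} used this operad to prove a chain rule. Blans--Blom \cite{BB1} extended both results to all differentiable $\infty$-categories, a class that contains the pointed compactly generated ones. Their theorem provides a functor of $(\infty,2)$-categories
\[
\partial_*\colon \Diff\longrightarrow\Mor
\]
into the Morita category of operads\footnote{Operads are strongly positive and live on an arbitrary stable presentable $\infty$-category; see Section~\ref{sec:transform}. On $\Sp$ they are the operads in spectra with $\sO(0)\simeq0$ and $\sO(1)\simeq\Sph$.} and bimodules. Blans \cite{Bl} used this functor to show that Koszul duality identifies $\Mor$ with a Morita category of cooperads.

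The linear part of this structure can be described without calculus. The stabilization of $\sC$ is a tensor product of presentable $\infty$-categories,
\[
\Sp(\sC)\simeq\sC\otimes\Sp\simeq\Funlex((\Sp^\omega)^\op,\sC),
\]
and the first derivative of a functor $F$ is postcomposition with $F$ followed by the reflection onto left exact functors. For the higher derivatives, the counterpart of the stabilization is the \emph{Goodwillie transform}
\[
\G(\sC)=\Alg_{\partial_*\id_\sC}(\Sp(\sC))
\]
of \cite{BB2}. That paper computes it for pointed spaces, for algebras over an operad, and for categories of diagrams and sheaves.

The aim of this paper is to identify $\G(\sC)$ for every $\sC$. The answer has the same form as in the linear case, with spectra replaced by the $\infty$-category $\Lie=\Alg_\LL(\Sp)$ of spectral Lie algebras.

\begin{introtheorem}\label{thm:A}
For every differentiable $\infty$-category $\sC$ there is an equivalence
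\[
\sC\otimes\Lie\simeq\Alg_{\partial_*\id_\sC}(\Sp(\sC)),
\]
compatible with the forgetful functors to $\Sp(\sC)$ and with colimit preserving functors in $\sC$.
\end{introtheorem}

Concretely, a $\partial_*\id_\sC$-algebra structure on $x\in\Sp(\sC)$ is the same as a spectral Lie algebra structure on the mapping spectra $\map(\Sigma^\infty c,x)$ that is natural in $c\in\sC$.

The derivatives of functors have a similar description. We can regard $\sC\otimes\Lie$ as the $\infty$-category of left exact functors $(\Lie^\omega)^\op\to\sC$, and we call these the \emph{Lie algebra objects} of $\sC$. Write $\ell_\sC$ for the reflection from reduced functors onto left exact functors.

\begin{introtheorem}\label{thm:B}
\leavevmode
\begin{enumerate}[\upshape(1)]
\item The reflection $\ell_\sC$ is left exact, and postcomposition with a reduced finitary functor $F\colon\sC\to\sD$ sends $\ell_\sC$-equivalences to $\ell_\sD$-equivalences.
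\item The resulting functor of $(\infty,2)$-categories $-\otimes\Lie\colon\Diff\to\Diff$ is equivalent to the Goodwillie transform. In particular, for $X\in\sC\otimes\Lie$ we have
\[
\ell_\sD(F\circ X)\simeq\partial_*F\circ_{\partial_*\id_\sC}X.
\]
\item The functor $\partial_*$ induces an equivalence of $(\infty,2)$-categories
\[
\colim\bigl(\Diff\xrightarrow{-\otimes\Lie}\Diff\xrightarrow{-\otimes\Lie}\cdots\bigr)\simeq\Mor .
\]
\end{enumerate}
\end{introtheorem}

Theorem~\ref{thm:A} suggests asking how derivatives interact with tensor products in general. The answer is simplest on the Koszul dual side. Write $B$ and $C$ for the bar and cobar constructions, $\lev$ for the levelwise tensor product of cooperads, and put
\[
\sO\bullet\sP=C(B\sO\lev B\sP).
\]
This is a derived version of Manin's black product of quadratic operads \cite{GK,Va}.

\begin{introtheorem}\label{thm:C}
If $\sC$ and $\sD$ are differentiable, then so is $\sC\otimes\sD$, and there is an equivalence of operads
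\[
\partial_*\id_{\sC\otimes\sD}\simeq\partial_*\id_\sC\bullet\partial_*\id_\sD .
\]
For operads $\sO$ on $\sA$ and $\sP$ on $\sB$ there is an equivalence
\[
\Alg_\sO(\sA)\otimes\Alg_\sP(\sB)\simeq\Alg_{\sO\bullet\sP}(\sA\otimes\sB).
\]
\end{introtheorem}

A presentable $\infty$-category is stable precisely if it is equivalent to its tensor product with $\Sp$. Categories of operadic algebras can be recognized in the same way.

\begin{introcorollary}\label{cor:D}
A differentiable $\infty$-category $\sC$ is equivalent to the $\infty$-category of algebras over an operad if and only if $\sC\simeq\sC\otimes\Lie$. In particular, $\Lie\otimes\Lie\simeq\Lie$.
\end{introcorollary}

Theorem~\ref{thm:A} also allows one to put arbitrary coefficients into theorems that describe a homotopy theory by Lie algebras. We do this in Section~\ref{sec:applications} for the theorem of Lurie and Pridham on formal moduli problems \cite{DAGX,Pr} and for Heuts's theorem on $v_n$-periodic spaces \cite{He}. For instance, formal moduli problems over $\QQ$ with values in $\sC$ are equivalent to rational $\partial_*\id_\sC$-algebras.

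\begin{remark}
The chain rule of \cite{BB1} is an input to our proofs. The closest earlier results are those of \cite{BB2}, where it is shown that $\G$ preserves products, cotensors and certain pullbacks and commutes with passage to sheaves. The last statement is the case of $\G(\sC\otimes\sD)\simeq\sC\otimes\G(\sD)$ in which $\sC$ consists of sheaves of pointed spaces. The idea of using $\G$ to transport statements from spaces to Lie algebras is due to Blans--Heuts \cite{BH}. Descriptions of $\partial_*\id_\sC$ and its dual of a different kind, as coendomorphism operads built from functors $\sC\to\Sp$, appear in \cite{Ch3,Ma,BB2}. The classical antecedent of Corollary~\ref{cor:D} is the fact that the Lie operad is the unit for the black product \cite{GK,Va}.
\end{remark}

\subsection*{Notations and conventions}
\begin{enumerate}[(1)]
\item From now on, category means $(\infty,1)$-category and $2$-category means $(\infty,2)$-category. The $2$-category of large categories is $\Cat$, and $\sS_*$ is the category of pointed spaces.
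\item We write $\Fun_*$, $\Funlex$ and $\FunR$ for the functors that preserve zero objects, finite limits and all small limits, respectively. The right adjoint of $F$ is $F^R$.
\item A \emph{localization} of presentable categories is a functor with a fully faithful right adjoint.
\end{enumerate}

\section{Differentiable categories}

\begin{definition}
A \emph{differentiable} category is a pointed presentable category in which filtered colimits commute with finite limits. These are the objects of a locally full subcategory $\Diff\subseteq\Cat$. Its $1$-morphisms are the functors that are \emph{reduced} and \emph{finitary}, meaning that they preserve zero objects and filtered colimits.
\end{definition}

We use the following facts about tensor products of presentable categories \cite[\S4.8.1]{HA}. There are equivalences
\[
\sC\otimes\sD\simeq\FunR(\sC^\op,\sD)\simeq\FunR(\sD^\op,\sC).
\]
In terms of the first, the right adjoint of $F\otimes G$ sends $X$ to $G^R\circ X\circ F^\op$. If $\sK$ is small and has finite colimits, then $\Ind(\sK)\otimes\sD\simeq\Funlex(\sK^\op,\sD)$. If $\sD$ is pointed, then $\Fun(J,\sS_*)\otimes\sD\simeq\Fun(J,\sD)$. Finally $\Sp(\sC)\simeq\sC\otimes\Sp$, and $x\in\Sp(\sC)$ corresponds to the functor $c\mapsto\map(\Sigma^\infty c,x)$. For a localization $\sE\to\sC$, we regard $\Sp(\sC)$ as a full subcategory of $\Sp(\sE)$ by means of the right adjoint.

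Our proofs proceed by reduction to pointed spaces, using the following standard presentation.

\begin{lemma}\label{lem:presentation}
For every differentiable category $\sC$ there are a small category $J_\sC$ with finite limits and localizations
\[
\Fun(J_\sC,\sS_*)\xrightarrow{L'_\sC}\sC'=\Funlex(J_\sC,\sS_*)\xrightarrow{L_\sC}\sC
\]
such that $L'_\sC$ has a finitary right adjoint and $L_\sC$ is left exact. The category $\sC'$ is differentiable.
\end{lemma}

\begin{proof}
Choose a regular cardinal $\kappa$ such that $\sC$ is $\kappa$-compactly generated and the category $\sK$ of $\kappa$-compact objects is closed under finite limits. Put $J_\sC=\sK^\op$, so that $\sC'\simeq\Ind(\sK)$. The subcategory $\sC'\subseteq\Fun(J_\sC,\sS_*)$ is closed under limits and filtered colimits. Hence it is differentiable, and its reflection $L'_\sC$ has the stated property.

Let $L_\sC$ be the finitary extension of the inclusion $\sK\to\sC$. Its right adjoint is the restricted Yoneda embedding, which is fully faithful. Every cospan in $\Ind(\sK)$ is a filtered colimit of cospans in $\sK$ \cite[Proposition 5.3.5.15]{HTT}. The embeddings of $\sK$ into $\Ind(\sK)$ and $\sC$ preserve pullbacks, and pullbacks commute with filtered colimits in both categories. So $L_\sC$ is left exact.
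\end{proof}

\begin{lemma}\label{lem:tensor}
Let $\sC$ and $\sD$ be differentiable. Then $L'_\sC\otimes L'_\sD$ is a localization with a finitary right adjoint, and $L_\sC\otimes L_\sD$ is a left exact localization. The categories $\sC'\otimes\sD'$ and $\sC\otimes\sD$ are differentiable.
\end{lemma}

\begin{proof}
The right adjoint of $L'_\sC\otimes L'_\sD$ identifies $\sC'\otimes\sD'$ with the functors $J_\sC\times J_\sD\to\sS_*$ that are left exact in each variable. These are closed under limits and filtered colimits, which proves the first claim and the differentiability of $\sC'\otimes\sD'$.

The functor $\sC'\otimes L_\sD\colon\Funlex(J_\sC,\sD')\to\Funlex(J_\sC,\sD)$ is left adjoint to postcomposition with $L_\sD^R$. As $L_\sD$ is left exact, it is therefore postcomposition with $L_\sD$, and so it is a left exact localization. By symmetry, so is $L_\sC\otimes\sD'$. Let $T_1$ and $T_2$ be the associated endofunctors of $\sC'\otimes\sD'$. The right adjoint of $L_\sC\otimes L_\sD$ identifies $\sC\otimes\sD$ with the objects that are local for both.

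Choose a regular cardinal $\kappa$ such that $T_1$ and $T_2$ preserve $\kappa$-filtered colimits. Put $T^0=\id$ and $T^{\alpha+1}=T_2T_1T^\alpha$, and take colimits at limit ordinals. For each $i$, the object $T^\kappa X$ is a $\kappa$-filtered colimit of $T_i$-local objects, so it is $T_i$-local. The map $X\to T^\kappa X$ induces an equivalence on maps into objects of $\sC\otimes\sD$. Thus $T^\kappa$ is the reflection onto $\sC\otimes\sD$. It is left exact because filtered colimits in $\sC'\otimes\sD'$ are. Finally, a left exact localization of a differentiable category is differentiable.
\end{proof}

\section{The Goodwillie transform}\label{sec:transform}

We start with the results from the literature on which the paper depends. Let $\sA$ and $\sB$ be stable presentable categories. A \emph{symmetric sequence} $M\in\SSeq(\sA,\sB)$ consists of symmetric functors $M_n\colon\sA^{\times n}\to\sB$, for $n\geq1$, that preserve colimits in each variable. Symmetric sequences are the $1$-morphisms of a $2$-category $\PrSym$, and they act on objects $x\in\sA$ \cite[\S3.2]{BB1}. The formulas are
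\[
(M\circ N)_I=\bigoplus_{E\in\mathrm{Part}(I)}M_E\circ\{N_J\}_{J\in E},
\qquad
M\circ x=\bigoplus_{n\geq1}M_n(x,\dots,x)_{h\Sigma_n}.
\]
Both expressions preserve all colimits in $M$ and sifted colimits in the other variable. We regard a colimit preserving functor as a symmetric sequence concentrated in arity one, and write $\unit$ for the identity.

An \emph{operad on $\sA$} is an algebra $\sO$ in $\SSeq(\sA,\sA)$ whose unit is an equivalence in arity one. Cooperads are defined dually. The category $\Alg_\sO(\sA)$ of left $\sO$-modules in $\sA$ is differentiable. Its forgetful functor $U$ is conservative, preserves sifted colimits and has a left adjoint $\free$.

The Morita $2$-category $\Mor$ has objects $(\sA,\sO)$. Its $1$-morphisms are bimodules in symmetric sequences, composed by the relative composition product $M\circ_\sO N$; see \cite[\S2]{Bl}.

\begin{theorem}[{\cite[Theorems 3.3.2 and 4.4.7]{BB1}}]\label{thm:chain}
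There is a functor of $2$-categories $\partial_*\colon\Diff\to\Mor$ that sends $\sC$ to $(\Sp(\sC),\partial_*\id_\sC)$ and a functor to its derivatives. On stable categories it restricts to a functor into $\PrSym$.
\end{theorem}

We abbreviate $\sO_\sC=\partial_*\id_\sC$. By \cite[\S5]{BB2} we have $\sO_{\sS_*}\simeq\LL$. Write $q_\sC=\Sigma^\infty\Omega^\infty$ for the comonad on $\Sp(\sC)$ and $\sQ_\sC=\partial_*q_\sC$ for the resulting cooperad.

\begin{theorem}[{\cite[Theorems 4.2.4 and 4.3.1]{BB1}}]\label{thm:koszul}
The bar and cobar constructions $B$ and $C$ are inverse equivalences between operads and cooperads on $\sA$. For differentiable $\sC$ there is an equivalence of cooperads $B\sO_\sC\simeq\sQ_\sC$.
\end{theorem}

For $\sA=\Sp$ the first statement goes back to Ching \cite{Ch2}.

\begin{theorem}[{\cite[Definition 2.26 and Theorem 5.7]{BB2}, \cite[Proposition 3.18]{BH}; see \cite[\S4]{Bl}}]\label{thm:lambda}
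There is a functor of $2$-categories $\Lambda\colon\Mor\to\Diff$ that sends $(\sA,\sO)$ to $\Alg_\sO(\sA)$ and a bimodule $M$ to the functor $M\circ_\sO-$. The composite $\partial_*\Lambda$ sends $(\sA,\sO)$ to $(\sA,\sO)$, and it is equivalent to the identity on mapping categories. In particular, $\partial_*\Lambda$ is an autoequivalence of $\Mor$.
\end{theorem}

\begin{definition}[\cite{BB2}]
The \emph{Goodwillie transform} is $\G=\Lambda\partial_*\colon\Diff\to\Diff$. Thus $\G(\sS_*)=\Lie$ and $\G(F)(X)=\partial_*F\circ_{\sO_\sC}X$.
\end{definition}

We also use some elementary properties of derivatives \cite[\S\S6.1--6.2]{HA}. A linear functor, that is, a reduced and excisive one, has derivatives concentrated in arity one. The underlying symmetric sequences of $\partial_*\Sigma^\infty$ and $\partial_*\Omega^\infty$ are $\unit$. On left exact functors $F$, the first derivative $\partial_1F$ is given by postcomposition on spectrum objects. On colimit preserving functors it is $F\otimes\Sp$. If $f$ is a colimit preserving functor of stable categories, then $\partial_n(Gf)\simeq\partial_nG\circ f^{\times n}$ and $\partial_n(fG)\simeq f\partial_nG$.

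In the rest of this section we determine how $\G$ acts on exact functors and on localizations. The tool is the following cell decomposition, which is exhaustive, so that no convergence question arises.

\begin{lemma}\label{lem:cells}
Let $\sO$ be an operad and $M$ a right $\sO$-module. Then $M$ is the colimit of a sequence of right modules $0=F_0\to F_1\to\cdots$ with $F_n/F_{n-1}\simeq V_n\circ\sO$, where $V_n$ is concentrated in arity $n$ and $V_1=M_1$. If $N$ is a left $\sO$-module with underlying symmetric sequence $\unit$, then $V_n\simeq(M\circ_\sO N)_n$.
\end{lemma}

\begin{proof}
Right modules form a stable category, with colimits computed on underlying symmetric sequences. Put $M^1=M$. Given a module $M^n$ that vanishes in arities below $n$, let $V_n$ be its arity $n$ part and let $M^{n+1}$ be the cofiber of $V_n\circ\sO\to M^n$. Since $\sO_1=\id$, the module $M^{n+1}$ vanishes in arities at most $n$. Hence $\colim_nM^n=0$, and we take $F_n$ to be the fiber of $M\to M^{n+1}$.

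The functor $-\circ_\sO N$ preserves colimits. So $M\circ_\sO N$ has an exhaustive filtration with layers $V_n\circ N\simeq V_n$, and these lie in distinct arities.
\end{proof}

\begin{lemma}\label{lem:nakayama}
Let $\sO$ be an operad.
\begin{enumerate}[\upshape(1)]
\item Let $f$ be a map of right $\sO$-modules, $N$ a left module with underlying symmetric sequence $\unit$, and $X$ an $\sO$-algebra with $UX=x$. If $(f\circ_\sO N)_n(x,\dots,x)$ is an equivalence for all $n$, then $f\circ_\sO X$ is an equivalence.
\item Let $g$ be a map of left $\sO$-modules and $N$ a right module with underlying symmetric sequence $\unit$. If $N\circ_\sO g$ is an equivalence, then so is $g$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), apply Lemma~\ref{lem:cells} to $M=\cof(f)$. Then $M\circ_\sO X$ has an exhaustive filtration with layers $(M\circ_\sO N)_n(x,\dots,x)_{h\Sigma_n}$, and these vanish.

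For (2), apply Lemma~\ref{lem:cells} to $N$. The cofiber of $N\circ_\sO g$ acquires an exhaustive filtration with layers $\cof(V_k\circ g)$, where $V_1=\unit$. Suppose that $g$ is an equivalence in arities below $n$. Then $V_k\circ g$ is an equivalence in arity $n$ for all $k\geq2$. So $\cof(g_n)\simeq\cof(N\circ_\sO g)_n\simeq0$, and we conclude by induction.
\end{proof}

\begin{construction}
Let $F\colon\sC\to\sD$ be a morphism of $\Diff$. The inclusion $\partial_1F\to\partial_*F$ extends to a map of right modules and a map of left modules,
\[
r_F\colon\partial_1F\circ\sO_\sC\to\partial_*F,
\qquad
l_F\colon\sO_\sD\circ\partial_1F\to\partial_*F .
\]
Both are equivalences in arity one. They induce transformations, natural in $F$,
\[
\alpha_F\colon(\partial_1F)\,U\to U\,\G(F),
\qquad
\beta_F\colon\free\circ\,\partial_1F\to\G(F)\circ\free .
\]
These are mates of each other, since both are adjoint to the inclusion of $\partial_1F(x)$ into $\partial_*F\circ x=U\G(F)(\free x)$.
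\end{construction}

\begin{proposition}\label{prop:exact}
Let $F,F'\colon\sC\to\sD$ be morphisms of $\Diff$.
\begin{enumerate}[\upshape(1)]
\item If $F$ is left exact, then $\alpha_F$ is an equivalence.
\item If $F$ preserves colimits, then $\beta_F$ is an equivalence and $\G(F)$ preserves colimits.
\item Let $\eta\colon F\to F'$ be a transformation and let $X\in\G(\sC)$ with $UX=x$. If the map $\partial_n(\eta\Omega^\infty)(x,\dots,x)$ is an equivalence for all $n$, then $\G(\eta)_X$ is an equivalence.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $N=\partial_*\Omega^\infty_\sC$. Theorem~\ref{thm:chain} gives $\partial_*F\circ_{\sO_\sC}N\simeq\partial_*(F\Omega^\infty)$, naturally in $F$. So (3) is Lemma~\ref{lem:nakayama}(1) for $f=\partial_*\eta$.

If $F$ is left exact, then $F\Omega^\infty$ is linear. Hence the source and target of $r_F\circ_{\sO_\sC}N$ are concentrated in arity one, and there the map is an equivalence because $r_F$ is. Now (1) follows from Lemma~\ref{lem:nakayama}(1).

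If $F$ preserves colimits, then $\Sigma^\infty F$ is linear. The same reasoning shows that $\partial_*\Sigma^\infty_\sD\circ_{\sO_\sD}l_F$ is an equivalence. By Lemma~\ref{lem:nakayama}(2), so are $l_F$ and $\beta_F$. It follows that $\G(F)\circ\free$ preserves colimits, so $\G(F)$ preserves finite coproducts of free algebras. It also preserves sifted colimits, by the formula for the bar construction. Every algebra is a geometric realization of free algebras. Therefore $\G(F)$ preserves all finite coproducts, and hence all colimits.
\end{proof}

The preservation of cotensors is due to Blans--Blom \cite[\S3]{BB2}. We include a short proof of the form we need.

\begin{proposition}\label{prop:cotensor}
Let $\sC$ be differentiable and $J$ a small category. The functors $\G(\ev_j)$ assemble into an equivalence $\gamma\colon\G(\sC^J)\to\G(\sC)^J$ over $\Sp(\sC^J)\simeq\Sp(\sC)^J$.
\end{proposition}

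\begin{proof}
Each $\ev_j$ preserves limits and colimits. By Proposition~\ref{prop:exact}, the maps $\alpha_{\ev_j}$ assemble into an equivalence $U\simeq U^J\gamma$ whose mate $\free^J\to\gamma\circ\free$ is also an equivalence. Both $U$ and $U^J$ are conservative and preserve geometric realizations, so $\gamma$ is an equivalence by \cite[Corollary 4.7.3.16]{HA}.
\end{proof}

\begin{corollary}\label{cor:local}
For $X\in\G(\sE)$, the functor $\Diff(\sE,\sC)\to\G(\sC)$ given by $F\mapsto\G(F)(X)$ preserves colimits and finite limits.
\end{corollary}

\begin{proof}
Let $\delta\colon\sC\to\sC^J$ be the diagonal. The adjunction $\colim\dashv\delta$ lies in $\Diff$, so $\G$ preserves it, and $\gamma\G(\delta)$ is the diagonal of $\G(\sC)$. A $J$-shaped diagram in $\Diff(\sE,\sC)$ is a morphism $F\colon\sE\to\sC^J$, and its colimit cocone is the unit $F\to\delta\colim F$. Applying $\gamma\G(-)(X)$ gives the unit of an adjunction whose right adjoint is the diagonal, which is a colimit cocone. For finite $J$ the adjunction $\delta\dashv\lim$ also lies in $\Diff$, and the dual argument applies.
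\end{proof}

The next proposition is the key step. It says that for the localizations of Lemma~\ref{lem:presentation}, locality of an algebra is detected on its underlying object.

\begin{proposition}\label{prop:localization}
Let $L\colon\sE\to\sC$ be a localization of differentiable categories with right adjoint $i$. Assume that $i$ is finitary or that $L$ is left exact. Then $\G(L)$ is a localization, and the essential image of its right adjoint consists of the algebras $X$ with $UX\in\Sp(\sC)\subseteq\Sp(\sE)$.
\end{proposition}

\begin{proof}
By Proposition~\ref{prop:exact}(2), the functor $\G(L)$ has a right adjoint $R$. Passing to right adjoints in $\beta_L$ gives $UR\simeq\Sp(i)U$. So $R$ is conservative and lands in the stated subcategory. It suffices to show that the unit $X\to R\G(L)X$ is an equivalence whenever $UX\in\Sp(\sC)$. Indeed, the triangle identity then shows that $R$ inverts the counit, so the counit is an equivalence. Write $UX=x=\Sp(i)(y)$.

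Suppose first that $i$ is finitary. Then $L\dashv i$ is an adjunction in $\Diff$, with unit $\eta$ say, and the unit of $\G(L)\dashv R$ is $\G(\eta)$. The functor $\Sp(i)$ is exact and finitary, so it preserves colimits. Therefore
\[
\partial_n(\eta\Omega^\infty)(x,\dots,x)\simeq\partial_n(\eta\Omega^\infty\Sp(i))(y,\dots,y)\simeq\partial_n(\eta\, i\,\Omega^\infty)(y,\dots,y).
\]
This is an equivalence because $\eta i$ is. Now apply Proposition~\ref{prop:exact}(3).

Suppose next that $L$ is left exact. Since $\alpha_L$ is the mate of $\beta_L$, the underlying map of the unit is the composite
\[
x\longrightarrow\Sp(i)\,\partial_1L(x)\xrightarrow{\ \Sp(i)\alpha_L\ }\Sp(i)\,U\G(L)X .
\]
The first map is the unit of $\partial_1L\dashv\Sp(i)$, which is an equivalence since $x\in\Sp(\sC)$. The second is an equivalence by Proposition~\ref{prop:exact}(1).
\end{proof}

\section{The proof}

We first construct the comparison functor of Theorem~\ref{thm:A}.

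\begin{construction}\label{con:mu}
Let $\sC$ be differentiable. For $c\in\sC$, let $e_c\colon\sS_*\to\sC$ be the colimit preserving functor with $e_c(S^0)=c$. The functor
\[
\sC\times\Lie\to\G(\sC),\qquad(c,Y)\mapsto\G(e_c)(Y)
\]
preserves colimits in $Y$ by Proposition~\ref{prop:exact}(2), and in $c$ by Corollary~\ref{cor:local}. So it induces a colimit preserving functor
\[
\mu_\sC\colon\sC\otimes\Lie\longrightarrow\G(\sC).
\]
For colimit preserving $F\colon\sC\to\sD$ we have $Fe_c\simeq e_{Fc}$. This gives an equivalence, natural in $F$,
\begin{equation}\label{eq:natural}
\mu_\sD\circ(F\otimes\Lie)\simeq\G(F)\circ\mu_\sC .
\end{equation}
Moreover, $\partial_1e_c$ is the functor $c\otimes-\colon\Sp\to\sC\otimes\Sp$. Hence the equivalences $\beta_{e_c}$ give
\begin{equation}\label{eq:free}
\mu_\sC\circ(\sC\otimes\free)\simeq\free .
\end{equation}
Passing to right adjoints, we see that $\mu_\sC^R$ commutes with the forgetful functors to $\Sp(\sC)$.
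\end{construction}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
We show that $\mu_\sC$ is an equivalence. For $\sC=\sS_*$ this holds because $e_{S^0}=\id$. For $\sC=\Fun(J,\sS_*)$, apply \eqref{eq:natural} to the functors $\ev_j$. This identifies $\gamma\mu_\sC$ with the standard equivalence $\Fun(J,\sS_*)\otimes\Lie\simeq\Fun(J,\Lie)$, so $\mu_\sC$ is an equivalence by Proposition~\ref{prop:cotensor}.

By Lemma~\ref{lem:presentation}, it remains to prove the following: if $L\colon\sE\to\sC$ is as in Proposition~\ref{prop:localization} and $\mu_\sE$ is an equivalence, then so is $\mu_\sC$. Taking right adjoints in \eqref{eq:natural} gives a commutative square
\[
\begin{tikzcd}
\G(\sC)\ar[r,"\mu_\sC^R"]\ar[d,"\G(L)^R"'] & \FunR(\sC^\op,\Lie)\ar[d,"-\circ L^\op"]\\
\G(\sE)\ar[r,"\mu_\sE^R","\sim"'] & \FunR(\sE^\op,\Lie).
\end{tikzcd}
\]
The right vertical functor is fully faithful, and its image consists of the functors that invert the $L$-equivalences. The same is true with $\Sp$ in place of $\Lie$. Since $U\colon\Lie\to\Sp$ is conservative, this image therefore consists of the objects whose underlying object in $\Sp(\sE)$ lies in $\Sp(\sC)$.

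By Proposition~\ref{prop:localization}, the left vertical functor is fully faithful and its image has the same description. The equivalence $\mu_\sE^R$ commutes with the forgetful functors, so it identifies the two images. Hence $\mu_\sC^R$ is an equivalence.
\end{proof}

\begin{remark}\label{rem:pullback}
A functor $\sC^\op\to\Lie$ preserves limits if and only if its composite with $U$ does. So Theorem~\ref{thm:A} provides a pullback square
\[
\begin{tikzcd}
\Alg_{\sO_\sC}(\Sp(\sC))\ar[r]\ar[d,"U"'] & \Fun(\sC^\op,\Lie)\ar[d,"U\circ-"]\\
\Sp(\sC)\ar[r] & \Fun(\sC^\op,\Sp).
\end{tikzcd}
\]
This is the concrete form stated in the introduction.
\end{remark}

We turn to Theorem~\ref{thm:B}. The following remark explains how $-\otimes\Lie$ becomes a functor of $2$-categories.

\begin{remark}\label{rem:objectwise}
Let $A\colon\Diff\to\Cat$ be a functor of $2$-categories. Suppose each $A(\sC)$ is given a class of morphisms $W(\sC)$, and that these classes are preserved by all $A(F)$. Regarded as full subcategories of arrow categories, they form a subfunctor $W\subseteq A^{[1]}$. The pushout $A\sqcup_{W\times[1]}W$ is computed objectwise, so it is a functor of $2$-categories with values $A(\sC)[W(\sC)^{-1}]$. A natural transformation out of $A$ factors through it, uniquely, if and only if its components invert the classes $W(\sC)$.
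\end{remark}

\begin{proposition}\label{prop:lambda}
The functors $\ell_\sC$ are left exact. There is a natural transformation
\[
\lambda\colon\Fun_*((\Lie^\omega)^\op,-)\longrightarrow\G
\]
of functors of $2$-categories $\Diff\to\Cat$ such that $\lambda_\sC\simeq\mu_\sC\ell_\sC$ for every $\sC$.
\end{proposition}

\begin{proof}
We first replace $\Lie^\omega$ by a larger category, so that the source becomes corepresentable. Let $\sK\subseteq\Lie$ consist of the $\kappa$-compact objects, where the regular cardinal $\kappa$ is chosen so that $\sK$ is closed under finite limits. Put
\[
\sE=\Ind(\sK^\op)=\Funlex(\sK,\sS_*).
\]
This category is differentiable. Restriction is an equivalence $\Diff(\sE,\sC)\simeq\Fun_*(\sK^\op,\sC)$, natural in $\sC$.

The inclusion $i\colon\sE\to\Fun(\sK,\sS_*)$ is the finitary right adjoint of a localization. By Propositions~\ref{prop:cotensor} and~\ref{prop:localization}, the functor $\gamma\G(i)$ identifies $\G(\sE)$ with $\Funlex(\sK,\Lie)$. Let $u\in\G(\sE)$ correspond to the inclusion $\sK\to\Lie$. By the Yoneda lemma, $u$ determines a natural transformation
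\[
\tilde\lambda_\sC\colon\Fun_*(\sK^\op,\sC)\simeq\Diff(\sE,\sC)\longrightarrow\G(\sC),\qquad F\mapsto\G(F)(u).
\]
Its components preserve colimits and finite limits by Corollary~\ref{cor:local}.

For $Y\in\sK$, the representable functor $h_Y=\Map(-,Y)\in\Fun_*(\sK^\op,\sS_*)$ corresponds to $\ev_Y\circ i$. So $\tilde\lambda_{\sS_*}(h_Y)\simeq Y$, naturally in $Y$, by the choice of $u$. Naturality of $\tilde\lambda$ now gives
\begin{equation}\label{eq:generators}
\tilde\lambda_\sC(e_c\circ h_Y)\simeq\G(e_c)(Y)=\mu_\sC(c\otimes Y),
\end{equation}
naturally in $c$ and $Y$.

Let $\tilde\ell_\sC\colon\Fun_*(\sK^\op,\sC)\to\sC\otimes\Lie$ be left adjoint to the restriction of limit preserving functors $\Lie^\op\to\sC$. It sends $e_c\circ h_Y$ to $c\otimes Y$. Since $\Fun_*(\sK^\op,\sC)\simeq\sC\otimes\Fun_*(\sK^\op,\sS_*)$, a colimit preserving functor out of this category is determined by its restriction along $(c,Y)\mapsto e_c\circ h_Y$. Hence \eqref{eq:generators} shows that $\tilde\lambda_\sC\simeq\mu_\sC\tilde\ell_\sC$. In particular $\tilde\ell_\sC$ is left exact, by Theorem~\ref{thm:A}.

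It remains to descend along the restriction functor
\[
\rho\colon\Fun_*(\sK^\op,\sC)\to\Fun_*((\Lie^\omega)^\op,\sC),
\]
which is natural in $\sC$. It is a localization, with right adjoint $\rho_*$ given by right Kan extension. Limit preserving functors on $\Lie^\op$ are right Kan extended from $(\Lie^\omega)^\op$, so $\tilde\ell_\sC\simeq\ell_\sC\rho$. Consequently $\ell_\sC\simeq\tilde\ell_\sC\rho_*$ is left exact, and $\tilde\lambda_\sC$ inverts the $\rho$-equivalences. By Remark~\ref{rem:objectwise}, the transformation $\tilde\lambda$ factors through the required $\lambda$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Since $\mu_\sC$ is an equivalence, the $\ell_\sC$-equivalences are exactly the maps inverted by $\lambda_\sC$. So (1) follows from Proposition~\ref{prop:lambda} and the naturality of $\lambda$.

By Remark~\ref{rem:objectwise}, inverting the $\ell_\sC$-equivalences defines a functor of $2$-categories $-\otimes\Lie$ that sends $F$ to $X\mapsto\ell_\sD(F\circ X)$. The transformation $\lambda$ induces a map from it to $\G$ with components $\mu_\sC$. This proves (2).

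For (3), consider the sequence
\[
\Diff\xrightarrow{\partial_*}\Mor\xrightarrow{\Lambda}\Diff\xrightarrow{\partial_*}\Mor\xrightarrow{\Lambda}\cdots.
\]
By (2), the cofinal subsequence on the copies of $\Diff$ is the sequence in the statement. The cofinal subsequence on the copies of $\Mor$ consists of equivalences, by Theorem~\ref{thm:lambda}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:D}]
If $\sC\simeq\sC\otimes\Lie$, then $\sC$ is the category of $\sO_\sC$-algebras by Theorem~\ref{thm:A}. Conversely, if $\sC=\Alg_\sO(\sA)$, then $\G(\sC)\simeq\sC$ by Theorem~\ref{thm:lambda}, and hence $\sC\otimes\Lie\simeq\sC$.
\end{proof}

\section{The K\"unneth formula}

Let $\sQ$ and $\sR$ be cooperads on $\sA$ and $\sB$. Their \emph{levelwise tensor product} is the symmetric sequence on $\sA\otimes\sB$ with
\[
(\sQ\lev\sR)_n(a_1\otimes b_1,\dots,a_n\otimes b_n)=\sQ_n(a_1,\dots,a_n)\otimes\sR_n(b_1,\dots,b_n).
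\]
For $\sA=\sB=\Sp$ this is the familiar Hadamard product; compare \cite{BCN}. We will obtain its cooperad structure from a universal property.

The category $\sA\times\sB$ is the product of $\sA$ and $\sB$ in $\PrSym$, so it carries a cooperad $\sQ\times\sR$. A symmetric sequence $H$ out of $\sA\times\sB$ splits into components $H_{p,q}$, each of which is a $(\Sigma_p\times\Sigma_q)$-symmetric multilinear functor on $\sA^{\times p}\times\sB^{\times q}$. Let $m\colon\sA\times\sB\to\sA\otimes\sB$ be the universal bilinear functor. Then $\bm=\partial_*m$ has the single nonzero component $\bm_{1,1}=m$.

\begin{lemma}\label{lem:levelwise}
For $V\in\SSeq(\sA\otimes\sB,\sA\otimes\sB)$ there is a natural equivalence
\[
\Map(\bm\circ(\sQ\times\sR),V\circ\bm)\simeq\Map(\sQ\lev\sR,V).
\]
\end{lemma}

\begin{proof}
The formula for the composition product gives $(\bm\circ(\sQ\times\sR))_{p,q}=\sQ_p\otimes\sR_q$ for $p,q\geq1$. It also shows that $(V\circ\bm)_{p,q}$ vanishes for $p\neq q$, and that
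\[
(V\circ\bm)_{n,n}(a_1,\dots,a_n;b_1,\dots,b_n)=\bigoplus_{\sigma\in\Sigma_n}V_n(a_1\otimes b_{\sigma(1)},\dots,a_n\otimes b_{\sigma(n)}).
\]
The group $\Sigma_n\times\Sigma_n$ permutes the summands transitively, and the stabilizer of $\sigma=\id$ is the diagonal. So projection onto that summand exhibits $(V\circ\bm)_{n,n}$ as coinduced from $V_n$. The lemma follows by adjunction.
\end{proof}

\begin{construction}\label{con:levelwise}
Let $\sM$ be the category of right $(\sQ\times\sR)$-comodules in $\SSeq(\sA\times\sB,\sA\otimes\sB)$. It is left tensored over $\SSeq(\sA\otimes\sB,\sA\otimes\sB)$. Let $W=\bm\circ(\sQ\times\sR)\in\sM$ be the cofree comodule on $\bm$. Since $V\circ W$ is cofree on $V\circ\bm$, Lemma~\ref{lem:levelwise} gives
\[
\Map_\sM(W,V\circ W)\simeq\Map(\sQ\lev\sR,V).
\]
Thus $\sQ\lev\sR$ is a coendomorphism object of $W$. By the dual of \cite[\S4.7.1]{HA} it is a coalgebra, and coalgebra maps $\sQ\lev\sR\to V$ correspond to left $V$-coactions on $W$ in $\sM$. Its counit is an equivalence in arity one, so it is a cooperad.

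The comultiplication corresponds under Lemma~\ref{lem:levelwise} to the composite
\[
\bm\circ(\sQ\times\sR)\to\bm\circ(\sQ\times\sR)^{\circ2}\to(\sQ\lev\sR)\circ\bm\circ(\sQ\times\sR)\to(\sQ\lev\sR)^{\circ2}\circ\bm .
\]
Projecting to $\sigma=\id$ shows that its component at a partition is the tensor product of the components of $\sQ$ and $\sR$ at that partition, as expected.
\end{construction}

\begin{construction}
Let $\sC$ and $\sD$ be differentiable, so that $\Sp(\sC\otimes\sD)\simeq\Sp(\sC)\otimes\Sp(\sD)$ and $\Sigma^\infty(c\otimes d)\simeq\Sigma^\infty c\otimes\Sigma^\infty d$. The functor
\[
(a,b)\longmapsto\Sigma^\infty(\Omega^\infty a\otimes\Omega^\infty b)\simeq q_\sC a\otimes q_\sD b
\]
is a $(q_{\sC\otimes\sD},q_\sC\times q_\sD)$-bicomodule, and as a right comodule it is cofree on $m$. By Theorem~\ref{thm:chain}, its derivatives give a left $\sQ_{\sC\otimes\sD}$-coaction on the right comodule $\bm\circ(\sQ_\sC\times\sQ_\sD)$. We obtain a map of cooperads
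\[
\tau_{\sC,\sD}\colon\sQ_\sC\lev\sQ_\sD\longrightarrow\sQ_{\sC\otimes\sD}.
\]
Under Lemma~\ref{lem:levelwise}, its underlying map corresponds to $\partial_*t$, where
\[
t\colon q_\sC a\otimes q_\sD b\to q_{\sC\otimes\sD}(a\otimes b)
\]
is $\Sigma^\infty$ applied to the map $\Omega^\infty a\otimes\Omega^\infty b\to\Omega^\infty(a\otimes b)$ adjoint to the tensor product of the counits.
\end{construction}

\begin{lemma}\label{lem:base}
The map $\tau_{\sS_*,\sS_*}$ is an equivalence.
\end{lemma}

\begin{proof}
Write $q=q_{\sS_*}$. The diagonal of $\Omega^\infty a$ and the counit give a transformation $d_n\colon qa\to a^{\otimes n}$. The $n$th cross effect of $q$ is $qa_1\otimes\dots\otimes qa_n$. On this cross effect, $d_n$ followed by the projection to $a_1\otimes\dots\otimes a_n$ is the tensor product of the counits, which becomes an equivalence after multilinearization. Hence the underlying spectrum of $\partial_nq$ is $\Sph$, and $\partial_nd_n$ has a retraction as a map of spectra.

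Diagonals are compatible with smash products, so $d_n\circ t\simeq d_n\otimes d_n$ under the equivalence $(a\otimes b)^{\otimes n}\simeq a^{\otimes n}\otimes b^{\otimes n}$. It follows that
\[
(\partial_*t)_{n,n}\colon\Sph\to\bigoplus_{\sigma\in\Sigma_n}\Sph
\]
has a retraction. By equivariance, each of its components has the same degree, up to sign, as the arity $n$ part $\Sph\to\Sph$ of $\tau_{\sS_*,\sS_*}$. This degree must therefore be $\pm1$.
\end{proof}

\begin{theorem}\label{thm:kunneth}
The map $\tau_{\sC,\sD}$ is an equivalence for all differentiable $\sC$ and $\sD$.
\end{theorem}

\begin{proof}
For a colimit preserving functor $F\colon\sC_0\to\sC_1$ of differentiable categories, put $f=F\otimes\Sp$. The equivalence $\Sigma^\infty F\simeq f\Sigma^\infty$ has a mate
\[
F\Omega^\infty\longrightarrow F\Omega^\infty f^Rf\simeq FF^R\Omega^\infty f\longrightarrow\Omega^\infty f .
\]
Applying $\Sigma^\infty$ gives a transformation $\epsilon_F\colon fq_{\sC_0}\to q_{\sC_1}f$. We need two properties of it.
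\begin{enumerate}[(a)]
\item If $F$ is left exact, then the mate is an equivalence, and hence so is $\partial_n\epsilon_F$.
\item If $F$ is a localization with a finitary right adjoint, then $\epsilon_Ff^R$ is an equivalence by the displayed formula. Since $f^R$ preserves colimits, $\partial_n\epsilon_F$ is an equivalence on tuples of objects in the image of $f^R$.
\end{enumerate}

Let $G\colon\sD_0\to\sD_1$ be a second colimit preserving functor, with $g=G\otimes\Sp$. We have $t\circ(\epsilon_F\otimes\epsilon_G)\simeq\epsilon_{F\otimes G}\circ(f\otimes g)(t)$. Indeed, both sides are $\Sigma^\infty$ applied to the map
\[
F\Omega^\infty a\otimes G\Omega^\infty b\to\Omega^\infty(fa\otimes gb)
\]
adjoint to the image under $f\otimes g$ of the tensor product of the counits. Take derivatives and project to $\sigma=\id$. For tuples $a=(a_1,\dots,a_n)$ and $b=(b_1,\dots,b_n)$, with $a\otimes b=(a_k\otimes b_k)_k$, we obtain a commutative square
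\[
\begin{tikzcd}[column sep=large]
f\sQ_{\sC_0,n}(a)\otimes g\sQ_{\sD_0,n}(b)\ar[r,"(f\otimes g)\tau"]\ar[d,"\partial_n\epsilon_F\otimes\partial_n\epsilon_G"'] & (f\otimes g)\sQ_{\sC_0\otimes\sD_0,n}(a\otimes b)\ar[d,"\partial_n\epsilon_{F\otimes G}"]\\
\sQ_{\sC_1,n}(fa)\otimes\sQ_{\sD_1,n}(gb)\ar[r,"\tau"] & \sQ_{\sC_1\otimes\sD_1,n}(fa\otimes gb).
\end{tikzcd}
\]
Elementary tensors generate a tensor product under colimits, so it is enough to test $\tau$ on such tuples. We apply the square three times, following Lemma~\ref{lem:presentation}.

First let $\sC_0=\Fun(J_\sC,\sS_*)$ and $\sD_0=\Fun(J_\sD,\sS_*)$, and let $F$ and $G$ be evaluation functors. Then $F\otimes G$ is an evaluation functor as well. The vertical maps are equivalences by (a), and the bottom map is an equivalence by Lemma~\ref{lem:base}. As $F$ and $G$ vary, the functors $f\otimes g$ are jointly conservative. So $\tau_{\sC_0,\sD_0}$ is an equivalence.

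Next let $F=L'_\sC$ and $G=L'_\sD$. By Lemma~\ref{lem:tensor}, property (b) applies to $F$, $G$ and $F\otimes G$. Since $f^R$ and $g^R$ preserve colimits, we have $(f\otimes g)^R\simeq f^R\otimes g^R$. So the vertical maps are equivalences when the $a_k$ and $b_k$ lie in the images of $f^R$ and $g^R$. The top map is an equivalence by the first step. As $ff^R\simeq\id$ and $gg^R\simeq\id$, it follows that $\tau_{\sC',\sD'}$ is an equivalence.

Finally let $F=L_\sC$ and $G=L_\sD$. By Lemma~\ref{lem:tensor}, property (a) applies to $F$, $G$ and $F\otimes G$. The top map is an equivalence by the second step, and $f$ and $g$ are essentially surjective. So $\tau_{\sC,\sD}$ is an equivalence.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
The category $\sC\otimes\sD$ is differentiable by Lemma~\ref{lem:tensor}. Theorems~\ref{thm:koszul} and~\ref{thm:kunneth} give
\[
\sO_{\sC\otimes\sD}\simeq C\sQ_{\sC\otimes\sD}\simeq C(B\sO_\sC\lev B\sO_\sD)=\sO_\sC\bullet\sO_\sD .
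\]
Now let $\sD=\Alg_\sP(\sB)$. Then $\sD\simeq\sD\otimes\Lie$ by Corollary~\ref{cor:D}, and $\sO_\sD\simeq\sP$ by Theorem~\ref{thm:lambda}. Using Theorem~\ref{thm:A}, we find that
\[
\sC\otimes\Alg_\sP(\sB)\simeq(\sC\otimes\sD)\otimes\Lie\simeq\G(\sC\otimes\sD)\simeq\Alg_{\sO_\sC\bullet\sP}(\Sp(\sC)\otimes\sB)
\]
for every differentiable $\sC$. Taking $\sC=\Alg_\sO(\sA)$ proves the second statement.
\end{proof}

\begin{remark}
The case $\sD=\sS_*$ of Theorem~\ref{thm:C} shows that $\sO\bullet\LL\simeq\sO$ for every operad $\sO$. The last display also shows that the tensor product of a category of operadic algebras with any differentiable category is a category of operadic algebras.
\end{remark}

\section{Applications}\label{sec:applications}

For a spectrum $E$, let $\Lie_E\subseteq\Lie$ be the full subcategory of Lie algebras whose underlying spectrum is $E$-local. It is presentable and closed under limits. Call $x\in\Sp(\sC)$ \emph{$E$-local} if all the spectra $\map(\Sigma^\infty c,x)$ are.

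\begin{corollary}\label{cor:Elocal}
For differentiable $\sC$, the category $\sC\otimes\Lie_E$ is equivalent to the category of $\partial_*\id_\sC$-algebras whose underlying object is $E$-local.
\end{corollary}

\begin{proof}
The category $\FunR(\sC^\op,\Lie_E)$ is the full subcategory of $\FunR(\sC^\op,\Lie)$ on the functors with $E$-local values. Apply Theorem~\ref{thm:A}.
\end{proof}

Let $\mathrm{Art}$ be the category of Artinian augmented $\mathbb{E}_\infty$-algebras over $\QQ$. A \emph{formal moduli problem with values in $\sC$} is a functor $\mathrm{Art}\to\sC$ that sends $\QQ$ to the terminal object and preserves pullbacks of cospans of maps that are surjective on $\pi_0$. The theorem of Lurie and Pridham \cite[Theorem 2.0.2]{DAGX}, \cite{Pr} identifies formal moduli problems with values in spaces with differential graded Lie algebras over $\QQ$. Up to a shift, these form the category $\Lie_\QQ$.

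\begin{corollary}
For differentiable $\sC$, the category of formal moduli problems over $\QQ$ with values in $\sC$ is equivalent to the category of rational $\partial_*\id_\sC$-algebras.
\end{corollary}

\begin{proof}
By the Yoneda lemma, a formal moduli problem with values in $\sC$ is the same as a limit preserving functor from $\sC^\op$ to formal moduli problems with values in spaces. These functors form the category $\sC\otimes\Lie_\QQ$, and Corollary~\ref{cor:Elocal} applies.
\end{proof}

Calaque--Campos--Nuiten \cite{CCN} extend the theorem of Lurie and Pridham by changing the source category $\mathrm{Art}$. The corollary changes the target instead.

Fix a prime and let $n\geq1$. Heuts \cite{He} proved that the localization $\sS_{v_n}$ of pointed spaces at the $v_n$-periodic equivalences is equivalent to $\Lie_{T(n)}$. The resulting functor $\Phi\colon\sS_*\to\Lie_{T(n)}$ lifts the Bousfield--Kuhn functor, and so it is left exact.

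\begin{corollary}
For differentiable $\sC$, the category $\sC\otimes\sS_{v_n}$ is equivalent to the category of $T(n)$-local $\partial_*\id_\sC$-algebras. If $\sC$ is compactly generated, there is a left exact functor $\Phi_\sC$ from $\sC$ to these algebras that inverts exactly the maps $X\to Y$ for which $\Map(c,X)\to\Map(c,Y)$ is a $v_n$-periodic equivalence for all compact $c$.
\end{corollary}

\begin{proof}
The first statement is Corollary~\ref{cor:Elocal} for $E=T(n)$. For the second, let $\Phi_\sC$ be postcomposition with $\Phi$:
\[
\sC\simeq\Funlex((\sC^\omega)^\op,\sS_*)\longrightarrow\Funlex((\sC^\omega)^\op,\Lie_{T(n)})\simeq\sC\otimes\Lie_{T(n)}.\qedhere
\]
\end{proof}

We do not claim that $\Phi_\sC$ is obtained by formally inverting these maps, as it is for $\sC=\sS_*$. We end with an instance of Theorem~\ref{thm:C} in ordinary algebra.

\begin{example}
Let $\sA=\sB=\sD(\QQ)$ be the derived category of $\QQ$, so that $\sA\otimes\sB\simeq\sD(\QQ)$. If $\sO$ is a finitely generated binary Koszul operad in vector spaces, then $B\sO$ is an operadic suspension of the linear dual of $\sO^!$ \cite{GK}. Operadic suspension is conjugation by the shift functor, so it does not change the category of algebras. Also, a cooperad concentrated in degree zero is an ordinary cooperad. Hence if $\sO$, $\sP$ and $\sO^!\lev\sP^!$ are all binary and Koszul, then $\sO\bullet\sP$ is an operadic suspension of Manin's black product $(\sO^!\lev\sP^!)^!$. This applies to the pre-Lie and associative operads, whose black product is the dendriform operad \cite{Va}. Therefore
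\[
\Alg_{\mathrm{preLie}}(\sD(\QQ))\otimes\Alg_{\mathrm{Ass}}(\sD(\QQ))\simeq\Alg_{\mathrm{Dend}}(\sD(\QQ)).
\]
\end{example}

\end{document}
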